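\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\Var}{\mathrm{Var}}

\title{Continuous symmetry breaking in random fields for lattice systems with power-law interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study spins $\sigma_x\in\R^N$ on $\Z^d$, bounded or unbounded, with the ferromagnetic interaction $|x-y|^{-d-s}$. They are subject to independent random fields, random anisotropies and random nearest-neighbor couplings of either sign. For $0<s<\min\{1,d/2\}$ we prove an infrared estimate valid at every temperature and every strength of disorder. It follows that: (a) for every $N$ and bounded spins, long-range order survives weak disorder at low temperature, so a continuous symmetry can be broken in an isotropic random field; (b) for $N=1,2$ this holds, also for unbounded spins, at all temperatures below the critical temperature of the pure system; (c) in the ordered phase with $N\geq2$ there is a continuum of random Gibbs measures, and for Gaussian fields the finite-volume measures converge along no deterministic sequence of tori. For $d=1,2$ and $N\geq2$, order is possible exactly when $s<d/2$, as the Imry--Ma argument predicts. The proof applies reflection positivity to the coarse-grained spin profile and never reflects the disorder.
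\end{abstract}

\section{Introduction}

Everywhere below, $\E$ is the average over the disorder and $\langle\cdot\rangle$ is the average over the spins at fixed disorder. The letters $C,c$ stand for positive constants that may change from line to line. They never depend on the length scales $L,\ell,R$.

The phases of a lattice system with quenched disorder are described by {\it random Gibbs measures}. Kondratiev, Kozitsky and Pasurek \cite{KKP} constructed them for unbounded spins with unbounded random couplings. They also obtained limiting measures and {\it metastates} by averaging over volumes, as a safeguard against the {\it chaotic size dependence} of Newman and Stein \cite{NS}. A general theory of this kind leaves two questions open: does the disorder allow more than one phase, and is the safeguard needed? For vector spins in a random field, the first is the question of Imry and Ma \cite{IM}.

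Let the spins have $N\geq2$ components and interact through $|x-y|^{-d-s}$. Turning the magnetization in a region of size $\ell$ costs an energy of order $\ell^{d-\min\{s,2\}}$, and the gain from an isotropic random field is of order $\ell^{d/2}$. Weak disorder should therefore be compatible with order exactly when
\begin{equation}\label{IM}
\min\{s,2\}<d/2,
\end{equation}
see \cite{IM,Bray}. The negative half of this prediction goes back to Aizenman and Wehr \cite{AW}; quantitative short-range versions are in \cite{DHP}.

The positive half is well understood for Ising spins. For nearest-neighbor interactions it is due to Imbrie \cite{Im} and Bricmont and Kupiainen \cite{BK}. Ding and Zhuang \cite{DZ} found a short proof, which was extended up to the critical temperature in \cite{DLX}. Power-law interactions were treated in \cite{COP,ABM,DHM}. All these proofs rest on contours, which a continuous symmetry does not provide. The classical substitutes are infrared bounds \cite{FILS} and correlation inequalities \cite{KP}, and a random field destroys both. Order is known for continuous spins with other kinds of disorder: Nishimori disorder \cite{GS}, dilution \cite{DG}, or a field confined to a subspace \cite{Cr}. The related problem for harmonic surfaces is solved in \cite{DEHP}. We are not aware of a proof of order for $N\geq2$ in an isotropic random field, in any dimension, for a summable translation-invariant interaction on $\Z^d$.

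Here we give such a proof for $s<\min\{1,d/2\}$. For $d=1,2$ this is the whole range (\ref{IM}). Under this condition we show that:
\begin{itemize}
\item[(a)] at any temperature and any strength of disorder, the magnetization of a cube of side $\ell$ differs from that of the whole system by at most $C\ell^{-\kappa}$ in mean square (Theorem \ref{T1});
\item[(b)] long-range order survives weak disorder, at low temperature for all $N$ and up to the pure critical temperature for $N\leq2$ (Theorem \ref{T2});
\item[(c)] in the ordered phase every direction of magnetization is realized by a random Gibbs measure, and for Gaussian fields the metastate is dispersed and the size dependence is chaotic (Theorem \ref{T3}).
\end{itemize}
Proposition \ref{P4} gives the converse for $s\geq d/2$. We do not reach the part $s\geq1$ of (\ref{IM}), which is non-empty for $d\geq3$. In particular, the nearest-neighbor problem in $d\geq5$ is not solved here.

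The key to (a) is a comparison with a system of independent cubes, each interacting with its own mirror images. By reflection positivity of the kernel \cite{FILS}, this replacement lowers the energy of every configuration. The amount is at least $c\ell^{d-s}$ per cube times the squared fluctuation at scale $\ell$. On the other hand, the two quenched pressures are almost equal. To see this we select one coarse-grained profile, nearly optimal for most realizations of the disorder in a cube, and impose its mirror images on all cubes. The disorder stays independent throughout.

Several ingredients have older sources. The coarse-graining is in the manner of Lebowitz and Penrose \cite{LP}. Reflections were applied to coarse-grained functionals, without disorder, by Giuliani, Lebowitz and Lieb \cite{GLL}. Concentration of free energies whose means agree by symmetry is the mechanism of \cite{FFS,DZ}.

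\section{Setup}

\subsection{General setting}

Fix $d\geq1$, $N\geq1$ and $s>0$. Put $\Phi(x)=|x|^{-d-s}$ for $x\in\Z^d\setminus\{0\}$, where $|\cdot|$ is the Euclidean norm, and $\Phi(0)=0$. The single-spin measure $\chi$ is a probability measure on $\R^N$ such that
\begin{equation}\label{chi}
\int e^{a|u|^4}\chi(du)<\infty\quad\text{for some }a>0.
\end{equation}
The uniform measure on the unit sphere and the $|\varphi|^4$ measure are examples.

The disorder $\omega$ consists of two independent i.i.d.\ families. The first is formed by real couplings $J_e$ on the nearest-neighbor edges. The second is formed by pairs $(h_x,A_x)$ on the sites, where $h_x\in\R^N$ and $A_x$ is a symmetric $N\times N$ matrix. All these variables have finite moments of every order, and any of them may vanish. We write
\[
v_x(u)=h_x\cdot u+u\cdot A_xu .
\]
The model is {\it isotropic} if $\chi$ and the law of the function $v_x$ are $O(N)$-invariant. The field is {\it Gaussian} if $h_x$ is a standard normal vector independent of $A_x$.

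For a configuration $\sigma:\Z^d\to\R^N$ that is periodic in all directions, let $\en(\sigma)$ be the average of $\sum_{y\in\Z^d}\Phi(x-y)\,\sigma_x\cdot\sigma_y$ over $x$ in a period cell. For finite $\Delta$, set $m_\Delta=|\Delta|^{-1}\sum_{x\in\Delta}\sigma_x$.

\subsection{The Gibbs fields}

Let $L\geq4$ be a power of $2$ and $\Lambda_L=\{-L/2+1,\dots,L/2\}^d$. We regard $\Lambda_L$ as a torus and extend configurations on it periodically. For $\varepsilon\geq0$, minus the energy is
\begin{equation}\label{U}
U_L(\sigma)=\tfrac12L^d\,\en(\sigma)+\varepsilon\sum_{e=\{x,y\}}J_e\,\sigma_x\cdot\sigma_y+\varepsilon\sum_{x\in\Lambda_L}v_x(\sigma_x),
\end{equation}
where $e$ runs over the edges $\{x,x+e_i\}$ with $x\in\Lambda_L$. The finite-volume Gibbs measure is
\[
\mu_L(\omega)(d\sigma)=Z_L^{-1}e^{\beta U_L(\sigma)}\prod_{x\in\Lambda_L}\chi(d\sigma_x),
\]
and $\langle\cdot\rangle$ is its expectation. The averaged measure $\E\langle\cdot\rangle$ is invariant under translations of the torus. The order parameter is
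\[
q_L=q_L(\beta,\varepsilon)=\E\langle|m_{\Lambda_L}|^2\rangle .
\]

In infinite volume, call $\xi$ {\it tempered} if $\sum_y\Phi(y)|\xi_y|<\infty$. For such $\xi$ and finite $\Delta$, the interactions in (\ref{U}) define the usual kernel $\pi_\Delta(\cdot|\omega,\xi)$. A {\it Gibbs measure} is carried by tempered configurations and has these kernels as conditional distributions. A {\it random Gibbs measure} is a measurable map $\omega\mapsto\mu(\omega)$ whose values are almost surely Gibbs measures. It is {\it covariant} if it commutes with translations almost surely. We put $m(\sigma)=\lim_{\ell\to\infty}m_{\Lambda_\ell}$ when the limit exists.

If the law of $(\omega,\mu_L(\omega))$ converges weakly along a subsequence to that of a pair $(\omega,\Gamma)$, the conditional law of $\Gamma$ given $\omega$ is called a {\it periodic metastate} \cite{AW}.

\section{The results}

\subsection{Theorems}

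In the three theorems we assume that
\begin{equation}\label{range}
0<s<\min\{1,d/2\},\qquad\text{and we fix}\quad 0<\kappa<\kappa_0=\frac{(1-s)(d/2-s)}{1+d/2-s}.
\end{equation}

\begin{theorem}\label{T1}
For every compact set of parameters $(\beta,\varepsilon)\in(0,\infty)\times[0,\infty)$ there is $C$ such that, for all $L$ and every cube $\Delta\subset\Lambda_L$ of side $\ell$,
\begin{equation}\label{main}
\E\langle|m_\Delta|^2\rangle-q_L=\E\langle|m_\Delta-m_{\Lambda_L}|^2\rangle\leq C\ell^{-\kappa}.
\end{equation}
If $\chi$ has compact support, one constant serves for all $\beta\geq1$ and $\varepsilon\leq1$.
\end{theorem}

Thus order in one sufficiently large cube forces order at all distances.

\begin{theorem}\label{T2}
Let $\delta>0$.
\begin{itemize}
\item[(a)] Let $N$ be arbitrary and $\max\{|u|:u\in\mathrm{supp}\,\chi\}=1$. There are $\beta_0<\infty$ and $\varepsilon_0>0$ such that $q_L(\beta,\varepsilon)\geq1-\delta$ for all $L$, all $\beta\geq\beta_0$ and all $\varepsilon\leq\varepsilon_0$.
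\item[(b)] Let $N\in\{1,2\}$, let $\chi$ be $O(N)$-invariant, and let $0<\beta'<\beta$. There is $\varepsilon_0>0$ such that, for $\varepsilon\leq\varepsilon_0$,
\[
\liminf_{L\to\infty}q_L(\beta,\varepsilon)\geq\liminf_{L\to\infty}q_L(\beta',0)-\delta .
\]
In particular, weak disorder preserves long-range order at every $\beta>\beta_c=\inf\{\beta':\liminf_Lq_L(\beta',0)>0\}$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T3}
Let the model be isotropic and $\liminf_Lq_L>0$.
\begin{itemize}
\item[(a)] There is $m_*>0$ such that, for every unit vector $n\in\R^N$, some covariant random Gibbs measure is carried by $\{m=m_*n\}$. If $N\geq2$, almost surely there is a continuum of mutually singular Gibbs measures.
\item[(b)] Suppose also that the field is Gaussian and $\varepsilon>0$. Under any periodic metastate, $m$ equals a constant $m(\Gamma)$ for $\Gamma$-almost all configurations. The law of $m(\Gamma)$ given $\omega$ is non-random, $O(N)$-invariant and different from $\delta_0$. No subsequence of $\mu_L(\omega)$ converges in probability.
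\end{itemize}
\end{theorem}

\begin{proposition}\label{P4}
Let $d\leq3$, $s\geq d/2$ and $N\geq2$. Let the model be isotropic, with spins on the unit sphere and a Gaussian field. Then $q_L\to0$ for all $\beta>0$ and $\varepsilon>0$.
\end{proposition}

Consequently, in dimensions one and two the Gaussian random field $O(N)$ model with $N\geq2$ has an ordered phase if and only if $s<d/2$.

\subsection{Comments}

\begin{itemize}
\item {\bf Theorem \ref{T1}.} This is an integrated infrared bound, see (\ref{IR}). It needs no symmetry in spin space and no correlation inequality, and the couplings $J_e$ may be strong and frustrated. The two restrictions in (\ref{range}) have separate origins. The gain $\ell^{d-s}$ must exceed both the cost $\ell^{d-1}$ of cutting the short bonds and the fluctuation $\ell^{d/2}$ of the free energy. We do not expect $\kappa_0$ to be optimal.
\item {\bf Theorem \ref{T2}.} Part (a) covers the XY and Heisenberg models with random fields or random anisotropy. For Ising spins, order in the range (\ref{range}) is known from \cite{COP,ABM,DHM}. Part (b) includes the one- and two-component $|\varphi|^4$ models and is an analog of the main result of \cite{DLX}. That $\beta_c<\infty$ for $\chi\neq\delta_0$ follows from the infrared bound for the pure system \cite{FILS}.
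\item {\bf Theorem \ref{T3}.} In a large torus the field selects a direction, but no fixed finite region determines which one. Passing to subsequences therefore cannot replace the averaging over volumes used in \cite{KKP}. For $N\geq2$ the metastate has no atoms among the magnetized states. Dispersed metastates of mean-field random field models were computed by K\"ulske \cite{Ku}.
\item {\bf Proposition \ref{P4}.} In substance this is due to Aizenman and Wehr \cite{AW}. We include a short proof so that the endpoint $s=d/2$ is covered in our setting. It combines a Mermin--Wagner argument with the inequality of Schwartz and Soffer \cite{SS}.
\end{itemize}

\section{The proof of the theorems}

We first state four lemmas, whose proofs are in Section \ref{S5}. The constants in them are uniform in $(\beta,\varepsilon)$ in the sense of Theorem \ref{T1}.

\subsection{The basic lemmas}

\begin{lemma}[Integrability]\label{L1}
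We have $\E\langle|\sigma_0|^4\rangle\leq C$. This remains true if a non-random translation-invariant function, bounded in modulus by $2\sum_x|\sigma_x|^2$, is added to $\beta U_L$.
\end{lemma}

Let $R\leq\ell\leq L/4$ be powers of $2$. Tile $\Z^d$ by the translates of $\{1,\dots,\ell\}^d$ by $\ell\Z^d$, called {\it cubes}. Let $\mathcal B_\ell$ be the set of cubes contained in $\Lambda_L$. The tiles of side $R$ are called {\it blocks}.

For a rectangular box $\Delta$, let $\sigma^\Delta$ be the extension of $\sigma|_\Delta$ to $\Z^d$ by repeated reflections in the faces of $\Delta$. These faces are planes lying halfway between lattice sites.

For $\Delta\in\mathcal B_{2\ell}$ and a direction $i$, number the layers of $\Delta$ perpendicular to $e_i$ by $j=-\ell+1,\dots,\ell$. Let $\bar\sigma_j$ be the mean of $\sigma$ over layer $j$.

\begin{lemma}[Bracketing]\label{L2}
There are weights $\gamma_1,\dots,\gamma_\ell\geq c/\ell$ with sum $1$ such that, with
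\[
D^i_\Delta\sigma=\sum_{j=1}^\ell\gamma_j(\bar\sigma_j-\bar\sigma_{1-j}),
\]
every configuration on the torus satisfies, for each $i$,
\begin{equation}\label{brack}
\sum_{\Delta\in\mathcal B_\ell}\ell^d\,\en(\sigma^\Delta)-L^d\,\en(\sigma)\geq c\,\ell^{d-s}\sum_{\Delta\in\mathcal B_{2\ell}}|D^i_\Delta\sigma|^2 .
\end{equation}
\end{lemma}

Let $\bar\Phi(x,y)$ be the average of $\Phi(x'-y')$ over $x'$ in the block of $x$ and $y'$ in the block of $y$. For $x$ in a cube $\Delta$, put
\[
w_x=\sum_{y\in\Z^d\setminus\Delta}|\Phi(x-y)-\bar\Phi(x,y)|,\qquad
W_x=\tfrac12w_x+\tfrac\varepsilon2\sum_{e\ni x,\ e\not\subset\Delta}|J_e| .
\]
The decoupled system is defined by
\begin{align}\label{UD}
U_\Delta(\sigma)={}&\tfrac12\sum_{x,y\in\Delta}\Phi(x-y)\,\sigma_x\cdot\sigma_y+\tfrac12\sum_{x\in\Delta,\ y\notin\Delta}\bar\Phi(x,y)\,\sigma_x\cdot\sigma^\Delta_y\\
&+\varepsilon\sum_{e=\{x,y\}\subset\Delta}J_e\,\sigma_x\cdot\sigma_y+\sum_{x\in\Delta}\big(\varepsilon v_x(\sigma_x)-W_x|\sigma_x|^2\big).\nonumber
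\end{align}
Here $y\notin\Delta$ ranges over $\Z^d\setminus\Delta$. Note that $U_\Delta$ depends only on $\sigma|_\Delta$.

\begin{lemma}[Decoupling]\label{L3}
We have $\sum_{x\in\Delta}w_x\leq C\ell^{d-1}R^{1-s}$. Moreover, with sums over $\Delta\in\mathcal B_\ell$,
\begin{align}
\sum_\Delta U_\Delta-U_L&\geq\tfrac12\Big(\sum_\Delta\ell^d\,\en(\sigma^\Delta)-L^d\,\en(\sigma)\Big)-2\sum_{x\in\Lambda_L}W_x|\sigma_x|^2,\label{up}\\
U_L-\sum_\Delta U_\Delta&\geq\tfrac12\sum_\Delta\ \sum_{x\in\Delta,\ y\notin\Delta}\bar\Phi(x,y)\,\sigma_x\cdot(\sigma_y-\sigma_y^\Delta).\label{low}
\end{align}
\end{lemma}

Let $Z_\Delta=\int e^{\beta U_\Delta}\prod_{x\in\Delta}\chi(d\sigma_x)$. The two quenched pressures are
\[
p_L=\frac{\E\log Z_L}{\beta L^d},\qquad p_{\ell,R}=\frac{\E\log Z_\Delta}{\beta\ell^d}.
\]

\begin{lemma}[Gluing]\label{L4}
For every $\eta>0$ there is $C$ such that
\[
p_{\ell,R}-p_L\leq C\big(\ell^{-1}+\ell^\eta R^{-d/2}\big).
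\]
\end{lemma}

\subsection{The proof of Theorem \ref{T1}}

By Jensen's inequality,
\[
\log\prod_\Delta Z_\Delta-\log Z_L=\log\big\langle e^{\beta(\sum_\Delta U_\Delta-U_L)}\big\rangle\geq\beta\Big\langle\sum_\Delta U_\Delta-U_L\Big\rangle .
\]
Lemmas \ref{L1} and \ref{L3} and the Cauchy--Schwarz inequality give
\[
\E\sum_xW_x\langle|\sigma_x|^2\rangle\leq CL^dR^{1-s}/\ell .
\]
Hence (\ref{up}), (\ref{brack}) and translation invariance yield
\[
p_{\ell,R}-p_L\geq c\,\ell^{-s}\,\E\langle|D^i_\Delta\sigma|^2\rangle-CR^{1-s}/\ell .
\]
Together with Lemma \ref{L4}, this gives
\[
\E\langle|D^i_\Delta\sigma|^2\rangle\leq C\big((R/\ell)^{1-s}+\ell^{s+\eta}R^{-d/2}\big).
\]
Let $\theta=1/(1+d/2-s)$. Then $\theta\in(0,1)$ and $(1-\theta)(1-s)=\theta d/2-s=\kappa_0$. Take $\eta=\kappa_0-\kappa$, and let $R$ be the largest power of $2$ not exceeding $\ell^\theta$. We obtain
\begin{equation}\label{D}
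\E\langle|D^i_\Delta\sigma|^2\rangle\leq C\ell^{-\kappa}.
\end{equation}

For $k\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$, let $\hat\sigma(k)=L^{-d}\sum_xe^{-\mathrm ik\cdot x}\sigma_x$ and $\rho(k)=\E\langle|\hat\sigma(k)|^2\rangle$. Then $\rho(0)=q_L$ and $\sum_k\rho(k)\leq C$. By translation invariance, every real function $g$ on the torus satisfies
\begin{equation}\label{spec}
\E\Big\langle\Big|\sum_xg(x)\sigma_x\Big|^2\Big\rangle=\sum_k\rho(k)\Big|\sum_xg(x)e^{\mathrm ik\cdot x}\Big|^2 .
\end{equation}
For the function $g$ that defines $D^i_\Delta$, the last modulus equals
\[
2\,\Big|\sum_{j=1}^\ell\gamma_j\sin\big(k_i(j-\tfrac12)\big)\Big|\ \prod_{i'\neq i}\Big|\frac1{2\ell}\sum_{j=1}^{2\ell}e^{\mathrm ik_{i'}j}\Big| .
\]
Suppose $|k|_\infty\leq1/\ell$. Then each factor of the product is at least $\cos1$, all the sines have the same sign, and the whole expression is at least $c\ell|k_i|$. Summing (\ref{D}) over $i$, we find that the shell $1/(2\ell)<|k|_\infty\leq1/\ell$ has $\rho$-mass at most $C\ell^{-\kappa}$. Shells with $\ell>L/4$ are empty. Therefore
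\begin{equation}\label{IR}
\sum_{0<|k|_\infty\leq r}\rho(k)\leq Cr^\kappa\qquad\text{for all }r>0 .
\end{equation}

Now let $\Delta$ be a cube of any side $\ell\leq L$. By (\ref{spec}), both sides of the equality in (\ref{main}) equal
\[
\sum_{k\neq0}\rho(k)\Big|\ell^{-d}\sum_{x\in\Delta}e^{\mathrm ik\cdot x}\Big|^2\leq\sum_{k\neq0}\rho(k)\min\Big\{1,\frac{\pi^2}{\ell^2|k|_\infty^2}\Big\}.
\]
By (\ref{IR}) this is at most $C\sum_{j\geq0}4^{-j}(2^j/\ell)^\kappa\leq C\ell^{-\kappa}$. $\square$

\subsection{The proof of Theorem \ref{T2}}

{\it Part (a).} Let $\Phi_*=\sum_x\Phi(x)$. Then $\frac12L^d\en(\sigma)=\frac12\Phi_*L^d-V(\sigma)$, where
\[
V(\sigma)=\frac{\Phi_*}2\sum_{x\in\Lambda_L}(1-|\sigma_x|^2)+\frac14\sum_{x\in\Lambda_L}\sum_{y\in\Z^d}\Phi(x-y)|\sigma_x-\sigma_y|^2\geq0 .
\]
The supremum over $\sigma$ of the modulus of the random part of $U_L$ has mean at most $C\varepsilon L^d$. So Jensen's inequality gives
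\[
\tfrac\beta2\,\E\langle V\rangle\leq\E\log\langle e^{\beta V/2}\rangle\leq C\beta\varepsilon L^d-\log\int e^{-\beta V}\prod_x\chi(d\sigma_x).
\]
Fix a unit vector in the support of $\chi$, and restrict the last integral to spins within distance $\tau\in(0,1)$ of it. This gives
\[
L^{-d}\,\E\langle V\rangle\leq C(\varepsilon+\tau)+C_\tau/\beta .
\]
Hence, as $\beta\to\infty$ and $\varepsilon\to0$, we have $\E\langle|\sigma_0|^2\rangle\to1$ and $\E\langle|\sigma_x-\sigma_0|^2\rangle\to0$ for each $x$, uniformly in $L$. Thus $\E\langle|m_\Delta|^2\rangle\to1$ for each fixed cube $\Delta$.

Choose $\ell$ so that the right side of (\ref{main}) is below $\delta/2$ for all $\beta\geq1$ and $\varepsilon\leq1$. Then choose $\beta_0,\varepsilon_0$ so that $\E\langle|m_\Delta|^2\rangle\geq1-\delta/2$ for all cubes of side at most $\ell$. The claim follows from (\ref{main}) if $L\geq\ell$, and by taking $\Delta=\Lambda_L$ otherwise.

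\medskip\noindent
{\it Part (b).} Fix a cube $\Delta$ of side $\ell$, let $L\geq2\ell$ and $\varepsilon\leq1$, and set
\[
Y=\ell^{-2d}\sum_{z\in\Lambda_L}\ \sum_{x,y\in\Delta+z,\ x\neq y}\sigma_x\cdot\sigma_y .
\]
For $t\in[0,1]$, let $P(t,\varepsilon)=L^{-d}\,\E\log\int e^{\beta U_L-tY}\prod_x\chi(d\sigma_x)$, and let $\langle\cdot\rangle_{\beta,t,\varepsilon}$ be the corresponding expectation. The function $P$ is convex in $t$, and $|\partial_\varepsilon P|\leq C$ by Lemma \ref{L1}. Therefore
\begin{align*}
L^{-d}\,\E\langle Y\rangle_{\beta,0,\varepsilon}&\geq\frac{P(0,\varepsilon)-P(t,\varepsilon)}t\geq\frac{P(0,0)-P(t,0)}t-\frac{C\varepsilon}t\\
&\geq L^{-d}\langle Y\rangle_{\beta,t,0}-\frac{C\varepsilon}t .
\end{align*}
Since $\Phi>0$ off the origin, there is $t>0$, depending only on $\ell$ and $\beta-\beta'$, with the following property. At $\varepsilon=0$, every coefficient of $\sigma_x\cdot\sigma_y$ in $\beta U_L-tY$ is at least its value in $\beta'U_L$.

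Ginibre's inequality \cite{Gi} states that, for $N\leq2$, invariant $\chi$ and non-negative coefficients, each $\langle\sigma_x\cdot\sigma_y\rangle$ is non-decreasing in each coefficient. So
\[
L^{-d}\langle Y\rangle_{\beta,t,0}\geq L^{-d}\langle Y\rangle_{\beta',0,0}\geq q_L(\beta',0)-C\ell^{-d}.
\]
Also $L^{-d}\,\E\langle Y\rangle_{\beta,0,\varepsilon}\leq\E\langle|m_\Delta|^2\rangle$. By (\ref{main}),
\[
q_L(\beta,\varepsilon)\geq q_L(\beta',0)-C\ell^{-\kappa}-C\varepsilon/t .
\]
It remains to choose first $\ell$ and then $\varepsilon_0$. $\square$

\subsection{The proof of Theorem \ref{T3}}

Let $\mathbf P_L$ be the law of $(\omega,\mu_L(\omega),\sigma)$, where $\sigma$ is sampled from $\mu_L(\omega)$ and the disorder of the torus is extended periodically. It is invariant under translations and under the simultaneous action of $O(N)$. By Lemma \ref{L1} these laws are tight.

Let $\mathbf P$ be a limit along a subsequence on which $q_L\to q>0$, and write $(\omega,\Gamma,\sigma)$ for the limiting triple. Every periodic metastate arises in this way. The measure $\mathbf P$ has the same invariances, $\omega$ has its original law, and $\sigma$ has conditional law $\Gamma$ given $(\omega,\Gamma)$. Also $\mathbf E|\sigma_0|^4\leq C$, so $\sigma$ is almost surely tempered.

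We claim that, for finite $\Delta$,
\begin{equation}\label{DLR}
\mathbf P(\sigma\in\cdot\mid\omega,\Gamma,\sigma_{\Delta^c})=\pi_\Delta(\cdot|\omega,\sigma).
\end{equation}
Let $f$ be bounded, continuous and local. By (\ref{chi}), $\pi_\Delta(f|\omega,\sigma)$ is a bounded continuous function of finitely many coordinates of $\omega$ and $\sigma$ and of the fields $b_x=\sum_{y\notin\Delta}\Phi(x-y)\sigma_y$, $x\in\Delta$. On the torus the conditional expectation has the same form, with the periodic images of $\Delta$ left out of $b_x$ and the couplings inside $\Delta$ changed by $O(L^{-d-s})$. Truncating $b_x$ to $|y|\leq r$ changes it by $O(r^{-s})$ in $L^1$, uniformly in $L$. Test the finite-volume identity against bounded continuous functions of $\omega$, $\Gamma$ and finitely many spins outside $\Delta$. Letting $L\to\infty$ and then $r\to\infty$ gives (\ref{DLR}).

By the ergodic theorem, $m_{\Lambda_\ell}\to m$ almost surely and in $L^2$. By (\ref{main}) and the fourth-moment bound, $\mathbf E|m|^2=q$. The variable $m$ is translation invariant and $\omega$ is ergodic, so $m$ is independent of $\omega$. Its law is $O(N)$-invariant.

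\medskip\noindent
{\it Part (a).} The variable $m$ is measurable with respect to the spins outside any finite set. Hence, for almost every value $u$ of $m$, the measure $\mathbf P(\cdot|m=u)$ is translation invariant, gives $\omega$ its original law, and satisfies (\ref{DLR}). Conditioning it on $\omega$ produces a covariant random Gibbs measure carried by $\{m=u\}$.

Fix such a $u\neq0$ and put $m_*=|u|$. Applying elements of $O(N)$ jointly to $\omega$ and $\sigma$ gives all directions. By Fubini's theorem, for almost every $\omega$ almost every direction occurs. Measures with different values of $m$ are mutually singular.

\medskip\noindent
{\it Part (b).} Let $\Var$ denote the variance under $\mu_L(\omega)$, summed over components. Gaussian integration by parts gives
\[
\beta\varepsilon L^d\,\E\,\Var(m_{\Lambda_L})=\E\Big[\sum_xh_x\cdot\langle m_{\Lambda_L}\rangle\Big]\leq CL^{d/2}.
\]
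With (\ref{main}), this yields $\limsup_L\E\,\Var(m_{\Lambda_\ell})\leq C\ell^{-\kappa}$. The variance is lower semicontinuous in the measure, so the same bound holds for $\mathbf E\,\Var_\Gamma(m_{\Lambda_\ell})$. Letting $\ell\to\infty$ shows that $m=m(\Gamma)$ almost surely. The stated properties of its law were proved above.

Finally, suppose that $\mu_L(\omega)$ converged in probability along a subsequence. In the corresponding limit, $\Gamma$ and hence $m$ would be functions of $\omega$. Being independent of $\omega$, the variable $m$ would be constant, and by symmetry zero. This contradicts $q>0$. $\square$

\subsection{The proof of Proposition \ref{P4}}

Add $t\sum_x\sigma^1_x$ to $U_L$, where $t\in(0,1)$ and the superscript denotes a component. Put $M=\E\langle\sigma_0^1\rangle$. Let $U^0$ consist of this term and the pair terms of (\ref{U}).

Fix a wave vector $k$ and put $g_x=\cos(k\cdot x)$. Let $\sigma(\theta)$ be obtained by rotating each $\sigma_x$ through the angle $\theta g_x$ in the $(1,2)$-plane. Replace $U^0(\sigma)$ by $U^0(\sigma(\theta))$, leaving the terms $v_x(\sigma_x)$ unchanged. By isotropy and independence of the $v_x$, neither $\E\log Z_L$ nor $\E\langle F(\sigma(\theta))\rangle$ depends on $\theta$, for any $F$.

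Take $F=\sum_xg_x\sigma^2_x$. Let $X$ and $X'$ be the first and second derivatives of $U^0(\sigma(\theta))$ at $\theta=0$. Differentiation gives
\[
\beta\,\E\,\mathrm{Cov}(F,X)=-M\sum_xg_x^2,\qquad\beta\,\E\,\Var X=-\E\langle X'\rangle\leq C(|k|^{d/2}+t)L^d .
\]
Here we used $\sum_z\Phi(z)\min\{1,|k|^2|z|^2\}\leq C|k|^{d/2}$, valid for $s\geq d/2$ and $d\leq3$. Since $\sum_xg_x^2\geq L^d/2$, the Cauchy--Schwarz inequality gives
\[
\E\,\Var F\geq\frac{cM^2L^d}{|k|^{d/2}+t}.
\]
Gaussian integration by parts gives $\beta\varepsilon\,\E\,\Var F\leq L^{d/2}(\E\langle F\rangle^2)^{1/2}$. By Parseval's identity, $\sum_k\E\langle F\rangle^2\leq L^{2d}$. Thus $M^4L^{-d}\sum_k(|k|^{d/2}+t)^{-2}\leq C$, and
\begin{equation}\label{M}
\limsup_{L\to\infty}M^4\leq C/\log(1/t).
\end{equation}

Suppose that $q_L\geq c$ along a subsequence, at $t=0$. By isotropy there are $c_1,c_2>0$ such that $\mathcal A=\{m^1_{\Lambda_L}\geq c_1\}$ has $\E\mu_L(\mathcal A)\geq c_2$. So $G=\log\mu_L(\mathcal A)$ is at least $\log(c_2/2)$ with probability at least $c_2/2$. By the Efron--Stein inequality its variance is at most $CL^d$, whence $\E G\geq-CL^{d/2}$. By convexity in $t$,
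\[
\beta tL^dM\geq\E\log\big(Z_L(t)/Z_L(0)\big)\geq\beta tL^dc_1+\E G .
\]
So $\limsup_LM\geq c_1$ for every $t$, contradicting (\ref{M}). $\square$

\section{The proof of the basic lemmas}\label{S5}

Put $\Omega_x=1+|h_x|^2+|A_x|^2+\sum_{e\ni x}J_e^2$. Since $\Phi$ is summable, Young's inequality gives, for every $b>0$,
\begin{equation}\label{stab}
\beta|U_L|\leq\sum_{x\in\Lambda_L}\big(b|\sigma_x|^4+C_b\Omega_x\big).
\end{equation}

\medskip\noindent
{\it Proof of Lemma \ref{L1}:} For compactly supported $\chi$ there is nothing to prove. In general, use (\ref{stab}) with $b=a/2$. Jensen's inequality gives $\log Z_L\geq-C\sum_x\Omega_x$. Then, by (\ref{chi}),
\[
\frac a2\Big\langle\sum_x|\sigma_x|^4\Big\rangle\leq\log\big\langle e^{(a/2)\sum_x|\sigma_x|^4}\big\rangle\leq C\sum_x\Omega_x .
\]
Take expectations and use translation invariance. The extra term allowed in the lemma does not affect the form of (\ref{stab}). $\square$

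\medskip
The next lemma is the reflection positivity of the power-law kernel \cite{FILS}, in the form we need. Write $x=(x_1,x_\perp)$. Let $\vartheta x=(1-x_1,x_\perp)$ and $S=\{x:1\leq x_1\leq n\}$. For functions $u,u'$ on $S$ that are periodic in $x_\perp$, define
\[
K(u,u')=\mathop{\mathrm{Av}}_{x_\perp}\ \sum_{x_1=1}^n\ \sum_{y\in S}\ \sum_{z\in\Z}\Phi(x_1+y_1-1+2nz,\ x_\perp-y_\perp)\,u_x\cdot u'_y ,
\]
where $\mathrm{Av}$ is the average over a period.

\begin{lemma}\label{L5}
The symmetric form $K$ is positive semidefinite. Let $\sigma$ be periodic, with period $2n$ in the first direction. Let $\sigma^+$ and $\sigma^-$ be the $\vartheta$-invariant configurations with the same periods that agree with $\sigma$ on $S$ and on $\vartheta S$, respectively. Then
\begin{equation}\label{refl}
\en(\sigma^+)+\en(\sigma^-)-2\en(\sigma)=\frac1nK(u,u),\qquad u=(\sigma-\sigma\circ\vartheta)|_S .
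\end{equation}
\end{lemma}

\noindent{\it Proof:} Let $f=\sigma|_S$ and $g=(\sigma\circ\vartheta)|_S$. Sort the pairs of sites according to whether they lie in translates of $S$ or of $\vartheta S$. This gives
\[
2n\,\en(\sigma)=Q(f)+Q(g)+2K(f,g)
\]
for a quadratic form $Q$. In the same way $2n\,\en(\sigma^+)=2Q(f)+2K(f,f)$ and $2n\,\en(\sigma^-)=2Q(g)+2K(g,g)$. This proves (\ref{refl}).

For $t\neq0$, the Fourier transform of $(t^2+|x_\perp|^2)^{-(d+s)/2}$ over $x_\perp\in\R^{d-1}$ is a positive multiple of $(|p|/|t|)^{\nu}\mathrm K_\nu(|p||t|)$. Here $\nu=(1+s)/2$ and $\mathrm K_\nu$ is the modified Bessel function. By the standard integral representation of $\mathrm K_\nu$, this transform equals
\[
c\int_{|p|}^\infty(\lambda^2-|p|^2)^{s/2}e^{-\lambda|t|}\,d\lambda .
\]
For $d=1$ the same formula holds with $p=0$. By Poisson summation, for each $k_\perp$,
\[
\sum_{x_\perp\in\Z^{d-1}}\Phi(t,x_\perp)e^{-\mathrm ik_\perp\cdot x_\perp}=\int_0^\infty e^{-\lambda|t|}\,\nu_{k_\perp}(d\lambda),\qquad t\neq0,
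\]
with a positive measure $\nu_{k_\perp}$. Finally, for $1\leq j,j'\leq n$,
\[
\sum_{z\in\Z}e^{-\lambda|j+j'-1+2nz|}=\frac{e^{-\lambda(j+j'-1)}+e^{-\lambda(2n+1-j-j')}}{1-e^{-2n\lambda}} .
\]
As a matrix in $(j,j')$, this is a sum of two positive semidefinite matrices of rank one. Expanding $u$ in transverse Fourier modes gives $K(u,u)\geq0$. $\square$

\medskip\noindent
{\it Proof of Lemma \ref{L2}:} Apply Lemma \ref{L5} with $n=L/2$ in each direction in turn. This shows that $\en(\sigma)$ is at most the average of $\en(\sigma^\Delta)$ over $\Delta\in\mathcal B_{L/2}$.

Next let $\Delta$ be a box of even side $n$ in some direction, and let $\Delta^\pm$ be its two halves in that direction. The configuration $\sigma^\Delta$ has period $2n$. Apply Lemma \ref{L5} to it at the middle plane of $\Delta$. The two reflected configurations are $\sigma^{\Delta^+}$ and $\sigma^{\Delta^-}$, so
\begin{equation}\label{half}
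\tfrac12\big(\en(\sigma^{\Delta^+})+\en(\sigma^{\Delta^-})\big)-\en(\sigma^\Delta)=\frac1{2n}K(u,u)\geq0 .
\end{equation}
Use (\ref{half}) repeatedly to pass from $\mathcal B_{L/2}$ to $\mathcal B_{2\ell}$. Then halve each $\Delta\in\mathcal B_{2\ell}$ in direction $i$, and afterwards in the other directions. It suffices to show that, in the halving in direction $i$, the right side of (\ref{half}) is at least $c\ell^{-s}|D^i_\Delta\sigma|^2$.

We may take $i=1$, $n=2\ell$ and $\Delta=\{-\ell+1,\dots,\ell\}^d$. For $1\leq j\leq2\ell$, put
\[
\tilde\gamma_j=\sum_{j'=1}^{2\ell}\ \sum_{z\in\Z}\ \sum_{y_\perp}\Phi(j+j'-1+4\ell z,\ y_\perp).
\]
Then $\tilde\gamma_j=\tilde\gamma_{2\ell+1-j}$. For $t\geq1$, the sum $\sum_{y_\perp}\Phi(t,y_\perp)$ is comparable to $t^{-1-s}$. Hence $c\ell^{-s}\leq\tilde\gamma_j\leq Cj^{-s}$ for $j\leq\ell$. Since $s<1$, the number $K(1,1)=\sum_{j=1}^{2\ell}\tilde\gamma_j$ is comparable to $\ell^{1-s}$. So the weights $\gamma_j=2\tilde\gamma_j/K(1,1)$, $1\leq j\leq\ell$, have sum $1$ and are at least $c/\ell$.

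For $j\leq\ell$, the transverse average of $u$ is $\bar\sigma_j-\bar\sigma_{1-j}$ both in layer $j$ and in layer $2\ell+1-j$. Therefore, componentwise, $K(u,1)=K(1,1)\,D^1_\Delta\sigma$. The Cauchy--Schwarz inequality for $K$ gives
\[
K(u,u)\geq K(1,1)\,|D^1_\Delta\sigma|^2\geq c\,\ell^{1-s}|D^1_\Delta\sigma|^2 .\qquad\square
\]

\medskip\noindent
{\it Proof of Lemma \ref{L3}:} For given $z$, at most $\ell^{d-1}|z|_1$ sites $x\in\Delta$ have $x+z\notin\Delta$. We split the pairs $x\in\Delta$, $y\notin\Delta$ according to the distance between their blocks.

If this distance is at most $2dR$, use $|\Phi-\bar\Phi|\leq\Phi+\bar\Phi$. The two kernels have the same sum over each pair of blocks, so these pairs contribute at most
\[
C\ell^{d-1}\sum_{0<|z|\leq CR}|z|^{1-d-s}\leq C\ell^{d-1}R^{1-s}.
\]
For the other pairs, $|\Phi-\bar\Phi|\leq CR|x-y|^{-d-s-1}$. They contribute at most
\[
C\ell^{d-1}R\sum_{|z|\geq R}|z|^{-d-s}\leq C\ell^{d-1}R^{1-s}.
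\]
This proves the first claim.

The kernel $|\Phi-\bar\Phi|$, restricted to pairs in different cubes, is symmetric and jointly periodic. Using $2|\sigma_x||\sigma_y|\leq|\sigma_x|^2+|\sigma_y|^2$, we get
\begin{equation}\label{w1}
\sum_\Delta\ \sum_{x\in\Delta,\ y\notin\Delta}|\Phi-\bar\Phi|\,|\sigma_x||\sigma_y|\leq\sum_{x\in\Lambda_L}w_x|\sigma_x|^2 .
\end{equation}
Apply this to the $2\ell$-periodic configuration $\sigma^\Delta$. By reflection symmetry all cubes contribute equally, so
\begin{equation}\label{w2}
\sum_{x\in\Delta,\ y\notin\Delta}|\Phi-\bar\Phi|\,|\sigma_x||\sigma^\Delta_y|\leq\sum_{x\in\Delta}w_x|\sigma_x|^2 .
\end{equation}
The terms $\varepsilon J_e\,\sigma_x\cdot\sigma_y$ on edges between different cubes have total modulus at most $\sum_x(W_x-\frac12w_x)|\sigma_x|^2$. This bound and (\ref{w1}) give (\ref{low}). The same bound, (\ref{w2}) and the identity
\[
\ell^d\,\en(\sigma^\Delta)=\sum_{x\in\Delta}\sum_{y\in\Z^d}\Phi(x-y)\,\sigma_x\cdot\sigma^\Delta_y
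\]
give (\ref{up}). $\square$

\medskip\noindent
{\it Proof of Lemma \ref{L4}:} Fix a cube $\Delta_0$. For a set $\mathcal C$ of configurations in $\Delta_0$, write $Z(\mathcal C)$ for the integral $Z_{\Delta_0}$ restricted to $\mathcal C$.

\smallskip\noindent
{\it Step 1: bounding the spins.} Let $\mathcal S=\{\sum_{x\in\Delta_0}|\sigma_x|^4\leq M\ell^d\}$. We claim that, for a suitable constant $M$,
\begin{equation}\label{s1}
\E\log Z_{\Delta_0}\leq\E\log Z(\mathcal S)+C\ell^{d/2}.
\end{equation}
If $\chi$ has compact support, choose $M$ so that $\mathcal S$ has full measure.

In general, $w_x\leq2\sum_y\Phi(y)$, and the argument for (\ref{w2}) also applies to the kernel $\bar\Phi$. So (\ref{stab}) holds for $U_{\Delta_0}$, with the sum over $\Delta_0$. We use it with $b=a/4$. Let $\Omega=\sum_{x\in\Delta_0}\Omega_x\geq\ell^d$. By (\ref{chi}),
\[
Z(\mathcal S^c)\leq e^{C\Omega-3aM\ell^d/4}.
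\]
Let $M_0=1+2\int|u|^4\chi(du)$ and $M\geq M_0$. The set $\{\sum_x|\sigma_x|^4\leq M_0\ell^d\}$ has product measure at least $1/2$, so $Z(\mathcal S)\geq e^{-C\Omega}$ with $C$ independent of $M$. Hence
\[
\log Z_{\Delta_0}-\log Z(\mathcal S)\leq\log2+\big(C_1\Omega-\tfrac34aM\ell^d\big)_+
\]
with $C_1$ independent of $M$. Choose $M\geq M_0$ with $\frac34aM\geq C_1\E\Omega_0$. Since $\E|\Omega-\E\Omega|\leq C\ell^{d/2}$, this proves (\ref{s1}).

\smallskip\noindent
{\it Step 2: choosing one profile.} Divide $\R^N$ into a grid of mesh $1/\ell$. Partition $\mathcal S$ into {\it cells} by recording, for each block in $\Delta_0$, the grid box that contains the mean of $\sigma$ over that block. Discard cells of zero measure. The spins in $\mathcal S$ are bounded by $(M\ell^d)^{1/4}$, so the number $\mathcal N$ of cells satisfies
\[
\log\mathcal N\leq C(\ell/R)^d\log(2\ell).
\]
Put $F_{\mathcal C}=\beta^{-1}\log Z(\mathcal C)$. Then
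\begin{equation}\label{s2}
\beta^{-1}\log Z(\mathcal S)\leq\max_{\mathcal C}F_{\mathcal C}+\beta^{-1}\log\mathcal N .
\end{equation}

Let $\xi=(\xi_j)$ list the following independent variables: $(h_x,A_x)$ for $x\in\Delta_0$, $J_e$ for $e\subset\Delta_0$, and $|J_e|$ for the edges leaving $\Delta_0$. The function $U_{\Delta_0}$ is affine in $\xi$, so $F_{\mathcal C}$ is convex in $\xi$. By the definition of $\mathcal S$, its gradient has Euclidean norm at most $C\ell^{d/2}$.

Let $\xi'_j=\xi_j\mathbf 1\{|\xi_j|\leq\ell^{\eta/2}\}$. All moments are finite, so $\E|\xi-\xi'|^2\leq C\ell^{-d}$. Hence
\[
\E\max_{\mathcal C}|F_{\mathcal C}(\xi)-F_{\mathcal C}(\xi')|\leq C .
\]
We use the following inequality \cite[Theorem 6.7]{BLM}. If $f$ is a function of independent variables and $\sum_j(f-\inf_jf)^2\leq\mathsf v$, where $\inf_j$ is the infimum over the $j$-th variable, then $\mathbb P(f>\E f+t)\leq e^{-t^2/2\mathsf v}$.

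By convexity, $F_{\mathcal C}(\xi')-\inf_jF_{\mathcal C}\leq2\ell^{\eta/2}|\nabla_jF_{\mathcal C}(\xi')|$. So the inequality applies to each $F_{\mathcal C}(\xi')$ with $\mathsf v=C\ell^{d+\eta}$. A union bound over the cells gives
\[
\E\max_{\mathcal C}F_{\mathcal C}\leq\max_{\mathcal C}\E F_{\mathcal C}+C\sqrt{\mathsf v(1+\log\mathcal N)} .
\]
Combining this with (\ref{s1}) and (\ref{s2}), we obtain a non-random cell $\mathcal C_*$ such that
\begin{equation}\label{s3}
\ell^{-d}\,\E F_{\mathcal C_*}\geq p_{\ell,R}-C\ell^\eta R^{-d/2}.
\end{equation}

\smallskip\noindent
{\it Step 3: reflecting the profile.} The group generated by the reflections in the faces of the cubes contains exactly one element $r_\Delta$ that maps $\Delta_0$ onto a given cube $\Delta$. It maps blocks to blocks. Since $L/\ell$ is even, these maps are compatible with the periodicity of the torus. Consider the event
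\[
\mathcal A=\big\{(\sigma\circ r_\Delta)|_{\Delta_0}\in\mathcal C_*\ \text{ for all }\Delta\in\mathcal B_\ell\big\}.
\]
For any two cubes, $\sigma^\Delta\circ r_{\Delta'}=\sigma\circ r_\Delta$ on $\Delta_0$. Hence, on $\mathcal A$, the means of $\sigma$ and $\sigma^\Delta$ over any block of $\Z^d$ differ by at most $\sqrt N/\ell$.

The kernel $\bar\Phi(x,\cdot)$ is constant on blocks and has sum $\sum_y\Phi(y)$. Also $\sum_x|\sigma_x|\leq M^{1/4}L^d$ on $\mathcal A$. So (\ref{low}) gives
\[
U_L\geq\sum_\Delta U_\Delta-CL^d/\ell\qquad\text{on }\mathcal A .
\]
Restrict $Z_L$ to $\mathcal A$. The resulting lower bound is $e^{-C\beta L^d/\ell}$ times a product of restricted partition functions, one for each cube. The kernels $\Phi$, $\bar\Phi$ and the law of the disorder are invariant under $r_\Delta$, so each factor has the law of $Z(\mathcal C_*)$. Taking logarithms and expectations,
\[
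p_L\geq\ell^{-d}\,\E F_{\mathcal C_*}-C/\ell .
\]
With (\ref{s3}), this proves the lemma. If $\chi$ has compact support, $\beta$ enters the estimates only through the last term of (\ref{s2}), so the constant is uniform in $\beta\geq1$. $\square$

\end{document}
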